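\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\begin{document}
\title[First $L^p$-Cohomology in Negative Curvature]
{On the First $L^p$-Cohomology of the Universal Cover of a
Finite-Volume Negatively-Curved Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that if a complete manifold of dimension $n \ge 3$ has finite volume
and pinched negative sectional curvature, then the first $L^p$-cohomology of
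its universal cover vanishes for $1 \le p \le n-1$. The pinching ratio is
arbitrary, and the range of $p$ is sharp in every dimension. We prove the same
vanishing for word-hyperbolic groups whose boundary is an $(n-1)$-sphere. The
main step is a finiteness theorem for the continua at infinity on which a
function of finite $p$-energy and all of its translates are constant.
\end{abstract}
\maketitle

\section{Introduction} \label{sect1}

This paper is about the universal cover of a finite-volume manifold with
pinched negative curvature. We find the exact range of exponents $p$ for which
the dimension alone forces its first $L^p$-cohomology to vanish.

Throughout, $M$ is a complete connected $n$-dimensional Riemannian manifold
with $\vol(M) < \infty$ and with sectional curvatures in $[-b^2,-a^2]$, where
$0 < a \le b$. It may be compact. We write $X$ for its universal cover and
$\Gamma$ for its fundamental group.

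Lott \cite{Lott} proved that the square-integrable harmonic forms on $M$ make
up a finite-dimensional space for every value of $b/a$. The earlier result of
Donnelly and Xavier \cite{DX} needed $b/a$ to be small. On $X$, the conjecture
of Dodziuk and Singer \cite{Dodziuk} predicts that square-integrable harmonic
forms occur only in the middle degree. Here too the classical vanishing
theorems, and their $L^p$ versions, need $b/a$ to be small. Our first result
removes this restriction in degree one. Let $H^1_{(p)}(X)$ be the space of
closed $L^p$ $1$-forms on $X$, modulo those which are differentials of $L^p$
functions.

\begin{theorem} \label{thm1}
If $n \ge 3$ and $1 \le p \le n-1$ then $H^1_{(p)}(X) = 0$. That is, every
function $f \in W^{1,p}_{loc}(X)$ with $df \in L^p$ is the sum of a constant
and an element of $L^p(X)$.
\end{theorem}

\begin{corollary} \label{cor1}
If $n \ge 3$ and $1 < p \le n-1$ then every $p$-harmonic function on $X$ with
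finite $p$-energy is constant. There are no nonzero square-integrable harmonic
forms on $X$ of degree $1$ or $n-1$.
\end{corollary}

The range in Theorem \ref{thm1} cannot be enlarged. On real hyperbolic space, a
smooth function on the closed ball model with nonconstant boundary values gives
a nonzero class for every $p > n-1$. The finite-volume quotient is also needed:
Anderson \cite{Anderson} constructed simply-connected manifolds of pinched
negative curvature, in every dimension, which carry nonzero square-integrable
harmonic $1$-forms.

Pansu \cite{Pansu2} proved the conclusion of Theorem \ref{thm1} for
$p < 1 + (n-2)a/b$. For $p=2$, see \cite{DX} and \cite{DS} for results under
curvature inequalities. For compact $M$, the theorem was also known when $n=3$,
by geometrization, and when the ideal boundary is quasisymmetric to a Loewner
space \cite{BP}. The case where $M$ is compact, $n=4$ and $p=2$ is contained in
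the recent proof of the Singer conjecture for closed aspherical $4$-manifolds
\cite{OA1}. We do not use these results.

Theorem \ref{thm1} is deduced from a finiteness theorem which holds for all
$p$. Call a smooth function $f$ on $X$ \emph{$p$-regular} if
$x \mapsto \sup_{B(x,1)} |df|$ lies in $L^p(X)$. Every class in $H^1_{(p)}(X)$
is represented by the differential of such a function. Fix $o \in X$, and for
$\xi \in \partial X$ let $c_\xi$ be the unit-speed ray from $o$ to $\xi$. By a
\emph{continuum} we mean a compact connected set with more than one point. A
continuum $F \subset \partial X$ is a \emph{level continuum} of $f$ if there is
a function $z_F : \Gamma \to \R$ such that for each $\gamma \in \Gamma$,
\begin{equation} \label{level}
\lim_{s \to \infty} f(\gamma^{-1} c_\xi(s)) = z_F(\gamma),
\quad \text{uniformly in } \xi \in F.
\end{equation}
We call $z_F$ the \emph{character} of $F$. The group $\Gamma$ acts on the set
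$\cZ$ of all characters by $(gz)(\gamma) = z(g^{-1}\gamma)$.

\begin{theorem} \label{thm2}
Let $1 \le p < \infty$ and let $f$ be $p$-regular. Then $\cZ$ is a finite union
of $\Gamma$-orbits.
\end{theorem}

For continuous boundary functions, the subsets on which all $\ell^p$-cohomology
classes are constant were introduced and studied by Bourdon and Kleiner
\cite{BK}. We make no continuity assumption at the boundary.

The method also applies to discrete groups.

\begin{theorem} \label{thm3}
Let $\Gamma$ be a word-hyperbolic group whose boundary is homeomorphic to
$S^{n-1}$, with $n \ge 3$. Then the first $\ell^p$-cohomology of $\Gamma$
vanishes for $1 \le p \le n-1$.
\end{theorem}

The infimum of the exponents for which the first $\ell^p$-cohomology is nonzero
is a quasi-isometry invariant studied by Pansu \cite{Pansu1} and Gromov
\cite[Section 8]{Gromov}. It is at most the conformal dimension of the
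boundary, and for general hyperbolic groups it can be smaller \cite{BP,BK}. The
conformal dimension is always at least the topological dimension. Theorem
\ref{thm3} says that for sphere boundaries, the smaller invariant satisfies the
same bound. When $n=3$ it also follows from the recent proof of Cannon's
conjecture \cite{OA2}.

Here is the idea. If $p \le n-1$ then finitely many translates of $f$ map a
large distance sphere onto a set of very small $(n-1)$-volume. Dimension theory
then produces level continua, and uncountably many characters if the class of
$df$ is nonzero. On the other hand, $\Gamma$ acts on the characters by
isometries of an affine $\ell^q$-space. The difference of two characters is
concentrated somewhere in $\Gamma$, which singles out a direction, while a
continuum spreads out in exponentially many other directions. A counting
argument shows that this is impossible if there are infinitely many orbits. The
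count is modelled on the inequality for independent generators in Rips' theory
\cite{GLP}, on Adams' work on trees and amenable relations \cite{Adams}, and on
the mass transport principle \cite{BLPS}. Packing numbers take the place of an
invariant measure.

\section{Geometry of the Universal Cover} \label{sect2}

We rescale so that $a = 1$. Write
$(x|y)_w = \frac12 (d(w,x) + d(w,y) - d(x,y))$. We recall some standard facts
\cite{Bourdon,BH}. The Gromov product extends continuously to
$X \cup \partial X$, and there is a $\delta > 0$ such that
\begin{equation} \label{hyp}
(x|x'')_w \ge \min \{ (x|x')_w, (x'|x'')_w \} - \delta .
\end{equation}
The formula $d_w(\xi,\eta) = e^{-(\xi|\eta)_w}$ defines a metric on the
topological sphere $\partial X$, and $d_{w'} \ge e^{-d(w,w')} d_w$. Balls and
diameters in $\partial X$ will refer to $d_o$. The quantity $(c_\xi(s)|y)_o$ is
at most $s$, and increases to $(\xi|y)_o$ as $s \to \infty$. Hence
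\begin{align}
d_o(\xi,\eta) \le e^{-s} & \implies d(c_\xi(s),c_\eta(s)) \le 4\delta,
\label{g1} \\
d(c_\xi(s),c_\eta(s)) \le 2r & \implies d_o(\xi,\eta) \le e^{r-s},
\label{g2} \\
d_o(\xi,\eta) \ge e^{-s} & \implies d_{c_\xi(s)}(\xi,\eta) \ge e^{-\delta}.
\label{g3}
\end{align}
For (\ref{g3}), use (\ref{hyp}) and the identity
$(\xi|\eta)_x = (\xi|\eta)_o - (x|\eta)_o$, valid for $x$ on $c_\xi$. The orbit
$\Gamma o$ is uniformly discrete. By volume comparison, a ball of radius $r$ in
$X$ contains at most $C e^{(n-1)br}$ of its points.

There is a $\Gamma$-invariant countable family of disjoint open horoballs,
empty if $M$ is compact, whose complement $X_0$ has compact quotient
\cite{Eberlein}. We choose the family so that $o \in X_0$. If a horoball $H$ of
the family has center $\zeta \in \partial X$ and $h = d(o,H)$, put
\[
\beta_H(x) = 2 (x|\zeta)_o - d(o,x) - h.
\]
Then $H = \{\beta_H > 0\}$, and on $H$ the function $\beta_H$ is the distance
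to $\partial H$. We have
\begin{equation} \label{depth}
\beta_H(c_\xi(s)) \le 2 \min\{ s, (\xi|\zeta)_o \} - s - h
\le (\xi|\zeta)_o - h.
\end{equation}
In particular, if $\xi$ is not the center of one of the horoballs then $c_\xi$
meets $X_0$ at arbitrarily large times. Two distinct horoballs with
$h_1,h_2 \le T$ satisfy
\begin{equation} \label{sep}
d_o(\zeta_1,\zeta_2) \ge e^{-T-3\delta},
\end{equation}
since otherwise (\ref{hyp}) would put $c_{\zeta_1}(T+3\delta)$ in both.

The next lemma is the usual construction of bounded geodesics by a Schmidt
game; compare \cite{McMullen}. Put $\theta = \log 2/\log 20$.

\begin{lemma} \label{cantor}
There is a $D_0 > 0$, depending only on $M$ and $o$, with the following
property. Put $r_* = e^{-\delta - D_0}$. For each $r > 0$ there are $C$ and
$s_0$ such that every continuum $F \subset \partial X$ with $\diam F \ge r$
carries a probability measure $\sigma$ for which
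\begin{enumerate}
\item $\sigma(E) \le C (\diam E)^\theta$ for all Borel sets $E$;
\item $d(c_\xi(s), \Gamma o) \le D_0$ for $\xi \in \supp \sigma$ and
$s \ge s_0$;
\item $\diam(y^{-1}F) \ge r_*$ whenever $\xi \in F$, $s \ge s_0$,
$y \in \Gamma$ and $d(c_\xi(s), yo) \le D_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $r_k = 20^{-k} r/2$ and define $T_k$ by $e^{-T_k - 3\delta} = 5 r_k$. We
choose $2^k$ closed balls of radius $r_k$ centered on $F$, starting from any
one ball for $k=0$. Let $\xi$ be the center of a ball of the $k$-th generation.
As $F$ is connected, it contains points at distances $r_k/4$, $r_k/2$ and
$3r_k/4$ from $\xi$. The balls of radius $r_{k+1}$ around these points lie in
the given ball and are at least $3r_{k+1}$ apart. By (\ref{sep}), at most one
horoball with $h \le T_k$ has its center within $2r_k$ of $\xi$. So two of the
three balls are at distance at least $r_{k+1}$ from the centers of all
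horoballs with $h \le T_k$. We keep these two.

Let $\sigma$ give mass $2^{-k}$ to each ball of the $k$-th generation. It is
supported on $F$. Distinct balls of that generation are at least $3r_k$ apart,
which gives (1).

Take $\xi \in \supp \sigma$ and a horoball $H$. If $T_{k-1} < h \le T_k$ with
$k \ge 1$, then $d_o(\xi,\zeta) \ge r_{k+1} \ge e^{-h-3\delta}/2000$. By
(\ref{depth}), $\beta_H \le 3\delta + \log 2000$ along $c_\xi$. If $h \le T_0$
then $d_o(\xi,\zeta) \ge r_1$, and (\ref{depth}) shows that $c_\xi(s) \notin H$
for $s \ge 2 \log(1/r_1)$. Since $X_0/\Gamma$ is compact, this gives (2) with
$D_0$ independent of $r$.

Finally, take $s_0 \ge \log(2/r)$. For $\xi \in F$ and $s \ge s_0$ there is an
$\eta \in F$ with $d_o(\xi,\eta) \ge e^{-s}$. Then (\ref{g3}) gives
$d_{yo}(\xi,\eta) \ge r_*$, which is (3).
\end{proof}

\begin{lemma} \label{smooth}
If $f \in W^{1,p}_{loc}(X)$ and $df \in L^p$ then there is a $p$-regular
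function $\widetilde f$ with $f - \widetilde f \in L^p(X)$.
\end{lemma}
\begin{proof}
Let $V$ be a maximal $1$-separated subset of $X$. Let $\{\chi_v\}$ be a smooth
partition of unity subordinate to $\{B(v,2)\}_{v \in V}$ with uniformly bounded
gradients. Put $\widetilde f = \sum_v f_v \chi_v$, where $f_v$ is the mean of
$f$ on $B(v,2)$. Balls of a fixed radius in $X$ are uniformly biLipschitz to
Euclidean balls. By the Poincar\'e inequality, both
$\sup_{B(v,2)} |d\widetilde f|$ and $\| f - \widetilde f \|_{L^p(B(v,2))}$ are
at most $C \|df\|_{L^p(B(v,6))}$. Now sum the $p$-th powers over $v$.
\end{proof}

For a $p$-regular function $f$, let $\rho_r(x)$ be the maximum of $|df|$ on the
closed ball of radius $r$ around $x$. Then
\begin{equation} \label{mean}
|df(y)|^p \le C \int_{B(y,1)} \rho_1^p \, d\vol .
\end{equation}
It follows that $|df|$ tends to zero at infinity, that $df \in L^{p'}$ for all
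$p' \ge p$, and that $\sum_{\gamma \in \Gamma} \rho_r(\gamma o)^p < \infty$ for
every $r$. Each translate $f \circ \gamma^{-1}$ is again $p$-regular. Since
$d(c_{g\xi}(s), g c_\xi(s)) \le d(o,go)$, if $F$ is a level continuum and
$g \in \Gamma$ then $gF$ is a level continuum, with character $g z_F$.

\section{Existence of Level Continua} \label{sect3}

We first show that a function which is almost constant on a connected piece of
a very large sphere is almost constant on the corresponding pieces of smaller
spheres.

\begin{lemma} \label{inward}
Let $f$ be $p$-regular. There is a function $\omega_f$, with
$\omega_f(s) \to 0$ as $s \to \infty$, having the following property. Suppose
that $0 \le s \le R$, that $F \subset \partial X$ is a continuum with
$\diam F \ge 2e^{-s}$, and that $|f(c_\eta(R)) - t| \le \kappa$ for all
$\eta \in F$. Then
\[
|f(c_\xi(s)) - t| \le \kappa + \omega_f(s) \quad \text{for all } \xi \in F.
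\]
\end{lemma}
\begin{proof}
Fix $\xi \in F$ and an integer $N \ge e^R$. By connectedness there are
$\xi_1, \ldots, \xi_N \in F$ with $d_o(\xi,\xi_i) = i e^{-s}/N$. Take
$u \in [s,R]$. By (\ref{g2}), a ball of radius $1$ in $X$ contains at most
$N e^{1+s-u} + 1 \le 4N e^{s-u}$ of the points $c_{\xi_i}(u)$. Let $\tau(s)$ be
the $L^p$-norm of $\rho_1$ on $X - B(o,s-1)$. From (\ref{mean}),
\[
\frac1N \sum_i |df(c_{\xi_i}(u))| \le
\Big( \frac1N \sum_i |df(c_{\xi_i}(u))|^p \Big)^{1/p}
\le C e^{(s-u)/p} \, \tau(s).
\]
Integrating in $u$, we find an $i$ with
$|f(c_{\xi_i}(s)) - f(c_{\xi_i}(R))| \le Cp \, \tau(s)$. By (\ref{g1}),
$|f(c_\xi(s)) - f(c_{\xi_i}(s))|$ is at most $4\delta$ times the supremum of
$|df|$ outside of $B(o,s-4\delta)$. Both bounds tend to zero with $1/s$.
\end{proof}

The next lemma is a form of a classical fact from dimension theory; compare
\cite{HW}.

\begin{lemma} \label{width}
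Let $\Lambda$ be a compact metric space, let
$\pi : \Lambda \to S^k \subset \R^{k+1}$ be a map which is not null-homotopic,
with $k \ge 1$, and let $\Psi$ be a map from $\Lambda$ to a compact polyhedron
of dimension less than $k$. Then some connected component $F$ of some fiber of
$\Psi$ has $\diam \pi(F) \ge 1$.
\end{lemma}
\begin{proof}
Suppose not. In a compact metric space, a component is the intersection of its
open-and-closed neighborhoods. So each fiber is a finite disjoint union of
compact sets whose images under $\pi$ have diameter less than $1$. Hence each
point of the polyhedron has a neighborhood whose preimage is a finite disjoint
union of open sets with the same property. Refine these neighborhoods to a
finite open cover of multiplicity at most $k$. We obtain a finite open cover
$\{O_j\}$ of $\Lambda$, of multiplicity at most $k$, with
$\diam \pi(O_j) < 1$.

Choose $x_j \in O_j$ and a subordinate partition of unity $\{\chi_j\}$. Put
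$\pi' = \sum_j \chi_j \, \pi(x_j)$. Then $|\pi' - \pi| < 1$, so $\pi$ is
homotopic to $\pi'/|\pi'|$. The image of the latter map lies in finitely many
linear subspaces of dimension at most $k$. It therefore omits a point of $S^k$,
and the map is null-homotopic. This is a contradiction.
\end{proof}

Given real functions $u_1, \ldots, u_N$ and $I \subset \{1, \ldots, N\}$, write
$u_I = (u_i)_{i \in I}$.

\begin{lemma} \label{grid}
Let $u_1, \ldots, u_N$ be continuous functions on a compact space $S$, with
$n \ge 3$. Suppose that
\begin{equation} \label{smallvol}
\sum_{|I| = n-1} \vol_{n-1}(u_I(S)) < \kappa^{n-1}.
\end{equation}
Then there are a map $\Psi$ from $S$ to a compact polyhedron of dimension at
most $n-2$, and a coset $A_1 \subset \R$ of $\kappa \Z$, such that
\begin{enumerate}
\item each $u_i$ has oscillation at most $\kappa$ on each fiber of $\Psi$;
\item for $t \in A_1$, the image under $\Psi$ of $\{u_1 = t\}$ lies in a
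compact polyhedron of dimension at most $n-3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose cosets $A_1, \ldots, A_N$ of $\kappa \Z$ independently and uniformly at
random. The probability that $u_I(S)$ meets $\prod_{i \in I} A_i$ is at most
$\kappa^{1-n} \vol_{n-1}(u_I(S))$. By (\ref{smallvol}), we can arrange that
this happens for no $I$ of size $n-1$. By compactness, there is a
$\beta \in (0,\kappa/2)$ such that at each point of $S$, at most $n-2$ of the
numbers $u_i$ are within $\beta$ of $A_i$.

Define $\psi_i : \R \to \R$ to send a number at distance at least $\beta$ from
$A_i$ to the nearest point of $A_i + \kappa/2$, and to be affine on each
remaining interval. Then $\psi_i$ is continuous and
$|\psi_i(u) - u| \le \kappa/2$. Put $\Psi = (\psi_i \circ u_i)_{i=1}^N$. At
each point, all but at most $n-2$ coordinates of $\Psi$ lie in
$A_i + \kappa/2$. So $\Psi$ maps to the $(n-2)$-skeleton of a cubical grid. On
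$\{u_1 = t\}$ with $t \in A_1$, the first coordinate is constant and is one of
the exceptional coordinates. This gives (2).
\end{proof}

\begin{proposition} \label{prop1}
Suppose that $n \ge 3$, that $p \le n-1$ and that $f$ is $p$-regular. Then
$\{ z(1) : z \in \cZ \}$ is a nonempty interval in $\R$, possibly a single
point.
\end{proposition}
\begin{proof}
Enumerate $\Gamma$ as $\gamma_1 = 1, \gamma_2, \ldots$ and put
$f_i = f \circ \gamma_i^{-1}$. Given $R$, identify $\partial X$ with the
distance sphere $S_R$ around $o$, and put $u_i(\xi) = f_i(c_\xi(R))$. By the
area formula, if $|I| = n-1$ then
\[
\vol_{n-1}(u_I(\partial X)) \le \int_{S_R} \prod_{i \in I} |df_i|
\le \sum_{i \in I} \int_{S_R} |df_i|^{n-1}.
\]
As $p \le n-1$, each $|df_i|^{n-1}$ is integrable on $X$. So for each $N$ there
is an $R_N \ge N$ for which $u_1, \ldots, u_N$ satisfy (\ref{smallvol}) with
$\kappa = 1/N$. Let $\Psi_N$ be the map given by Lemma \ref{grid}.

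Suppose that for all large $N$ we have a continuum $E_N$ in a fiber of
$\Psi_N$, and that $\diam E_N \ge r > 0$. We claim that a subsequence converges
to a level continuum. For $i \le N$, let $z_N(\gamma_i)$ be one of the values
of $u_i$ on $E_N$. By Lemma \ref{inward}, if $2e^{-s} \le r$ and
$0 \le s \le R_N$ then
\begin{equation} \label{approx}
|f_i(c_\xi(s)) - z_N(\gamma_i)| \le 1/N + \omega_{f_i}(s)
\quad \text{for } \xi \in E_N.
\end{equation}
In particular, $z_N(\gamma_i)$ is bounded in $N$. After passing to a
subsequence, $z_N$ converges pointwise to some $z$, and $E_N$ converges in the
Hausdorff metric to a continuum $F$. Letting $N \to \infty$ in (\ref{approx})
shows that $F$ is a level continuum with character $z$.

Fix a homeomorphism $\partial X \to S^{n-1}$. Lemma \ref{width}, applied to it
and to $\Psi_N$, gives continua $E_N$ with diameters bounded below. Thus $\cZ$
is nonempty.

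Now let $F_1$ and $F_2$ be level continua. Put $t_j = z_{F_j}(1)$, and suppose
that $t_1 < t < t_2$. Fix $\xi_j \in F_j$. For each $N$, choose $t_N'$ in the
coset $A_1$ of Lemma \ref{grid} with $|t_N' - t| \le 1/N$. For large $N$, we
have $u_1 < t_N'$ on $F_1$ and $u_1 > t_N'$ on $F_2$. So $\{u_1 = t_N'\}$
separates $\xi_1$ from $\xi_2$. By the Phragm\'en--Brouwer property of
$S^{n-1}$ \cite[Chapter II]{Wilder}, one of its components $\Lambda_N$ already
does so. Being connected, $F_1$ and $F_2$ lie in different components of
$\partial X - \Lambda_N$. Any round disk which contains $\Lambda_N$ has
connected complement, and so contains $F_1$ or $F_2$. Hence $\diam \Lambda_N$
is bounded below.

By Lemma \ref{inward}, for each large $s$ and all large $N$ we have
$|f(c_\eta(s)) - t_N'| \le \omega_f(s)$ on $\Lambda_N$. Also
$f(c_{\xi_j}(s)) \to t_j \ne t$ as $s \to \infty$, and $|df| \to 0$ at
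infinity. Using (\ref{g1}), we can therefore fix an $s$ such that for all large
$N$, the set $\Lambda_N$ avoids the balls of radius $e^{-s}$ around $\xi_1$ and
$\xi_2$.

Identify $\partial X - \{\xi_1,\xi_2\}$ with $S^{n-2} \times \R$ and let $\pi$
be the projection to $S^{n-2}$. As $\Lambda_N$ separates $\xi_1$ from $\xi_2$,
Borsuk's separation criterion \cite[Chapter VI]{HW} says that
$\pi|_{\Lambda_N}$ is not null-homotopic. By Lemmas \ref{width} and
\ref{grid}(2), there is a continuum $E_N \subset \Lambda_N$ in a fiber of
$\Psi_N$ with $\diam \pi(E_N) \ge 1$. Since $\pi$ is uniformly continuous
outside of the two balls, $\diam E_N$ is bounded below. The limiting level
continuum has $z(1) = \lim t_N' = t$.
\end{proof}

\section{The Space of Characters} \label{sect4}

In this section and the next, $f$ is $p$-regular for some $p \in [1,\infty)$.
Let $\cK \subset \cZ$ be the set of characters of level continua with diameter
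at least $r_*$. By parts (2) and (3) of Lemma \ref{cantor},
\begin{equation} \label{ZK}
\cZ = \Gamma \cK .
\end{equation}

Put $q = 2p$ and $\varphi(\gamma) = f(\gamma^{-1} o)$. For $g \in \Gamma$, the
function $g\varphi - \varphi$ lies in $\ell^p(\Gamma) \subset \ell^q(\Gamma)$.
So $\Gamma$ acts isometrically on the affine space
\[
\Aff = \varphi + \ell^q(\Gamma),
\]
with the distance $\|z - z'\|_q$. A subset of $\Aff$ is
\emph{$\epsilon$-separated} if distinct points of it are at distance at least
$\epsilon$. Let $N(\epsilon)$ be the largest size of an $\epsilon$-separated
subset of $\cK$.

For each $z \in \cK$, choose a level continuum $F$ with character $z$ and
$\diam F \ge r_*$. Let $\sigma$ be the measure from Lemma \ref{cantor}, with
$r = r_*$. For an integer $i \ge 0$ and $\xi \in \supp \sigma$, let $y_i(\xi)$
be the first element $y$, in a fixed enumeration of $\Gamma$, which minimizes
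$d(yo, c_\xi(i))$. This distance is at most $D = \max\{D_0,s_0\}$, and it is at
most $D_0$ if $i \ge s_0$. Let $\sigma_i$ be the probability measure on
$\Gamma$ obtained by pushing $\sigma$ forward under $y_i$. From (\ref{g2}) and
Lemma \ref{cantor}(1),
\begin{equation} \label{spread}
\max_{y \in \Gamma} \sigma_i(y) \le C e^{-\theta i}.
\end{equation}
Here and below, the constants do not depend on $z$.

\begin{proposition} \label{prop2}
The set $\cK$ lies in $\Aff$. There is a $d < \infty$ such that
$N(\epsilon) \le C \epsilon^{-d}$ for $0 < \epsilon < 1/2$. In particular, the
closure of $\cK$ is compact.
\end{proposition}
\begin{proof}
Put $\varrho(\gamma) = (2D+1) \rho_{2D+1}(\gamma o)$. Then
$\varrho \in \ell^p(\Gamma)$ and
\[
|f(\gamma^{-1} y_{i+1}(\xi) o) - f(\gamma^{-1} y_i(\xi) o)|
\le \varrho(\gamma^{-1} y_i(\xi)).
\]
By (\ref{level}) and the decay of $df$, we have
$f(\gamma^{-1} y_i(\xi) o) \to z(\gamma)$ as $i \to \infty$. Put
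$a_i(\gamma) = \sum_y \sigma_i(y) \varrho(\gamma^{-1} y)$. Summing and
integrating gives
\begin{equation} \label{tail}
\int |z(\gamma) - f(\gamma^{-1} y_j(\xi) o)| \, d\sigma(\xi)
\le \sum_{i \ge j} a_i(\gamma).
\end{equation}
As $y_0 = 1$, the case $j = 0$ says that $|z - \varphi| \le \sum_i a_i$.
Minkowski's inequality, Jensen's inequality with (\ref{spread}), and
interpolation give respectively
\[
\|a_i\|_p \le \|\varrho\|_p, \qquad
\|a_i\|_\infty \le C e^{-\theta i/p}, \qquad
\|a_i\|_q \le C e^{-\theta i/q}.
\]
Thus $z \in \Aff$.

Given $\epsilon$, choose $j \le C \log(1/\epsilon)$ so that
$\sum_{i \ge j} \|a_i\|_q \le \epsilon/16$ for all $z \in \cK$. Choose $\tau$,
bounded below by a fixed power of $\epsilon$, so that
$j (\tau \|\varrho\|_p)^{1/2} \le \epsilon/16$. Let $\Omega$ be the set of
$\gamma$ such that $\varrho(\gamma^{-1}y) > \tau$ for some $y$ with
$d(o,yo) \le j + D$. It does not depend on $z$, and
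\[
|\Omega| \le C \tau^{-p} e^{(n-1)bj} \le C \epsilon^{-C}.
\]
For $i < j$ we have $a_i \le \tau$ off $\Omega$, so
$\|a_i\|_{\ell^q(\Gamma - \Omega)} \le (\tau \|\varrho\|_p)^{1/2}$. Hence
\begin{equation} \label{off}
\|z - \varphi\|_{\ell^q(\Gamma - \Omega)} \le \epsilon/8 .
\end{equation}

Next choose $j' \le C \log(1/\epsilon)$ so that
$|\Omega| \sum_{i \ge j'} \|a_i\|_\infty \le \epsilon/8$ for all $z \in \cK$.
Summing (\ref{tail}) over $\Omega$, we find for each $z$ an element
$y \in \Gamma$ with $d(o,yo) \le j' + D$ and
\begin{equation} \label{on}
\sum_{\gamma \in \Omega} |z(\gamma) - f(\gamma^{-1} y o)| \le \epsilon/8 .
\end{equation}
By (\ref{off}) and (\ref{on}), two characters with the same $y$ are within
$\epsilon/2$ of each other. The number of possible $y$ is at most
$C e^{(n-1)bj'} \le C\epsilon^{-d}$ for a suitable $d$.
\end{proof}

We now record the branching of a continuum. In the next lemma, one should read
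$g \in \cS_R(x,y)$ as saying that $x$ is reached by going a distance $R$ from
$y$ toward $g$.

\begin{lemma} \label{branch}
There are a constant $C_1$ and subsets $\cS_R(x,y) \subset \Gamma$, for
positive integers $R$ and $x,y \in \Gamma$, with the following properties.
\begin{enumerate}
\item $\cS_R(gx,gy) = g \, \cS_R(x,y)$ for all $g \in \Gamma$.
\item Given $R$, $y$ and $g$, there are at most $C_1$ elements $x$ such that
$g \in \cS_R(x,y)$.
\item Given $L$, the following holds for all large $R$. For every $z \in \cK$
and every probability measure $m$ on $\Gamma$, there are at least $L$ elements
$y \in \Gamma$ such that
\[
d(o,yo) \le R + D_0, \qquad z \in y\cK, \qquad m(\cS_R(1,y)) \ge 3/4 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $g \in \Gamma$, the set $\{ \xi : (\xi|go)_o > A \}$ has diameter at most
$e^{\delta - A}$. Fix $A$ so that its $\sigma$-measure is at most $1/8$, for
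all $g$ and all $z \in \cK$. Declare that $g \in \cS_R(x,y)$ if
\[
|d(xo,yo) - R| \le D_0 \quad \text{and} \quad (yo|go)_{xo} \le A + D_0 .
\]
Then (1) is clear.

If $g \in \cS_R(x,y)$ then
$(xo|go)_{yo} = d(xo,yo) - (yo|go)_{xo} \ge R - A - 2D_0$. If also
$g \in \cS_R(x',y)$ then $(xo|x'o)_{yo} \ge R - A - 2D_0 - \delta$, so
$d(xo,x'o) \le 2A + 6D_0 + 2\delta$. This bound does not depend on $R$, and (2)
follows.

For (3), take $R \ge s_0$. By the choice of $A$ and Markov's inequality, the
set of $\xi \in \supp \sigma$ for which
$m\{ g : (\xi|go)_o \le A \} \ge 3/4$ has $\sigma$-measure at least $1/2$. For
such a $\xi$, put $y = y_R(\xi)$. Then $|d(o,yo) - R| \le D_0$ and
\[
(yo|go)_o \le (c_\xi(R)|go)_o + D_0 \le (\xi|go)_o + D_0 ,
\]
so $m(\cS_R(1,y)) \ge 3/4$. By Lemma \ref{cantor}(3), $y^{-1}z \in \cK$. By
(\ref{spread}), at least $e^{\theta R}/(2C)$ distinct elements $y$ arise in
this way.
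\end{proof}

\section{Proof of Theorem \ref{thm2}} \label{sect5}

We write $\| \cdot \|$ for the total variation norm of a measure, normalized so
that probability measures have norm one. Balls in $\Aff$ are open.

For distinct $z,z' \in \Aff$, define a probability measure on $\Gamma$ by
\[
m(z,z') = \frac{|z - z'|^q}{\|z - z'\|_q^q}.
\]
It satisfies $m(gz,gz') = g_* m(z,z')$. For unit vectors
$v_1,v_2 \in \ell^q(\Gamma)$, H\"older's inequality gives
$\| \, |v_1|^q - |v_2|^q \|_1 \le 2q \|v_1 - v_2\|_q$. Therefore, if
$w,v \ne z'$ then
\begin{equation} \label{stable}
\| m(w,z') - m(v,z') \| \le 4q \, \frac{\|w - v\|_q}{\|w - z'\|_q}.
\end{equation}

We will attach a direction to $z$ by averaging $m(z,z')$ over nearby points
$z'$. Given $r > 0$ and a finite Borel measure $\lambda$ on $\Aff$, put
\[
k_r(z,z') = \max\{ 0, 1 - \|z - z'\|_q/r \}, \qquad
W^\lambda(z) = \int k_r(z,z') \, d\lambda(z').
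\]
Where $W^\lambda(z) > 0$, let $P^\lambda_z$ be the probability measure
$k_r(z,\cdot) \lambda / W^\lambda(z)$. There it depends continuously on $z$, in
total variation. We need a version of Lebesgue's differentiation theorem.

\begin{lemma} \label{diff}
Suppose that $\lambda$ has compact support, and that the $\epsilon$-separated
subsets of its support have size $O(\epsilon^{-d})$. Then there is a sequence
of radii $r \to 0$ along which, for every bounded Borel function $h$,
\[
\int |h(z') - h(z)| \, dP^\lambda_z(z') \longrightarrow 0
\]
in $\lambda$-measure, as a function of $z$.
\end{lemma}
\begin{proof}
We may assume that $\lambda$ is a probability measure. Put
\[
\mathcal H(r) = - \int \log \lambda(B(z,r)) \, d\lambda(z) \ge 0.
\]
The support can be partitioned into $O(r^{-d})$ Borel sets of diameter less
than $r$, and $\mathcal H(r)$ is at most the entropy of this partition. So
$\mathcal H(r) \le d \log(1/r) + C$. Hence there is a sequence $r \to 0$ along
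which $\mathcal H(r/2) - \mathcal H(2r) \le C_3$, where $C_3 = d \log 4 + 1$.

For such an $r$ and for $T > 1$, let $G$ be the set of $z \in \supp \lambda$
with $\lambda(B(z,2r)) \le T \lambda(B(z,r/2))$. By Markov's inequality, its
complement has measure at most $C_3/\log T$. If $z \in G$ and $z' \in B(z,r)$
then
\[
W^\lambda(z) \ge \tfrac12 \lambda(B(z,r/2)) \ge \tfrac1{2T} \lambda(B(z',r)).
\]
By Fubini's theorem, every $h_1 \in L^1(\lambda)$ satisfies
\[
\int_G \int |h_1(z')| \, dP^\lambda_z(z') \, d\lambda(z)
\le 2T \|h_1\|_{L^1(\lambda)}.
\]
Write $h = h_0 + h_1$ with $h_0$ continuous on $\supp \lambda$. Then as
$r \to 0$,
\[
\int_G \int |h(z') - h(z)| \, dP^\lambda_z(z') \, d\lambda(z)
\le o(1) + (2T+1) \|h_1\|_{L^1(\lambda)}.
\]
We can take $T$ arbitrarily large, and then $\|h_1\|_{L^1(\lambda)}$
arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By (\ref{ZK}), it is enough to show that $\cK$ is finite. Suppose that it is
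infinite.

\emph{Choice of scales.} Put $\eta = 1/(128q)$ and $C_2 = \eta^{-d-1}$. By
Proposition \ref{prop2}, there is a sequence $\epsilon_k \to 0$ with
$N(\eta \epsilon_k) \le C_2 N(\epsilon_k)$. Put $N_k = N(\epsilon_k)$. As $\cK$
is infinite, $N_k \to \infty$. Let $I_k \subset \cK$ be an
$\epsilon_k$-separated set with $N_k$ elements. Let $J_k \subset \cK$ be a
maximal $\eta\epsilon_k$-separated set, so $|J_k| \le C_2 N_k$.

Fix $L > 4 C_1 C_2$, and then fix $R$ as in Lemma \ref{branch}(3). We omit $R$
from the notation $\cS_R$. Let $Y$ be the finite set of $y \in \Gamma$ with
$d(o,yo) \le R + D_0$. It contains $1$.

\emph{Limit measures.} After passing to a subsequence, the measures
\[
\frac{1}{N_k} \sum_{v \in J_k} \delta_v \qquad \text{and} \qquad
\frac{1}{N_k} \sum_{z \in I_k \cap y\cK} \delta_z \quad (y \in Y)
\]
converge weakly on the compact set $\overline{\cK}$. Call the limits $\mu$ and
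$\nu_y$. Each point of $I_k \cap y\cK$ is within $\eta\epsilon_k$ of a point of
$J_k$, and also of a point of $yJ_k$. Since $2\eta < 1$, distinct points of
$I_k$ give distinct points of $J_k$, and of $yJ_k$. Writing $\mu_y = y_*\mu$,
we obtain
\begin{equation} \label{dom}
\nu_y \le \mu, \qquad \nu_y \le \mu_y .
\end{equation}

Put $\lambda = \sum_{y \in Y} \mu_y$ and $h_y = d\mu_y/d\lambda$. By
(\ref{dom}), $\nu_y$ is absolutely continuous with respect to $\lambda$, and
$h_1$ and $h_y$ are positive $\nu_y$-almost everywhere. If $h_y(z) > 0$ and
\[
\int |h_y(z') - h_y(z)| \, dP^\lambda_z(z') \le \kappa \, h_y(z)
\]
with $\kappa < 1$, then $P^{\mu_y}_z$ is defined and
$\|P^{\mu_y}_z - P^\lambda_z\| \le 2\kappa$. So by Lemma \ref{diff}, we can fix
$r > 0$ and then $\beta > 0$ such that for each $y \in Y$, the open set
\[
U_y = \big\{ z : W^\mu(z) > \beta, \ W^{\mu_y}(z) > \beta, \
\| P^\mu_z - P^{\mu_y}_z \| < 1/16 \big\}
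\]
satisfies $\nu_y(\Aff - U_y) < 1/(4|Y|)$.

Call $z \in I_k$ \emph{good} if $\lambda(B(z,\epsilon_k/2)) \le \beta/32$, and
if $z \in U_y$ for every $y \in Y$ with $z \in y\cK$. The balls
$B(z,\epsilon_k/2)$ are disjoint, so the first condition fails for at most
$32\|\lambda\|/\beta$ points. By weak convergence, for large $k$ the second
fails for at most $N_k/4$ points. As $N_k \to \infty$, at least $N_k/2$ points
are good when $k$ is large.

\emph{Directions.} Where $W^{\mu_y}(z) > 0$, define a measure on $\Gamma$, of
mass at most one, by
\[
m_y(z) = \int_{z' \ne z} m(z,z') \, dP^{\mu_y}_z(z').
\]
The action is isometric, so $m_y(z) = y_* m_1(y^{-1}z)$.

Let $z$ be good. Then $P^\mu_z(B(z,\epsilon_k/2)) \le 1/32$, so $m_1(z)$ has
mass at least $31/32$. Apply Lemma \ref{branch}(3) to its normalization. We get
at least $L$ elements $y \in Y$ with $z \in y\cK$ and
$m_1(z)(\cS(1,y)) \ge \frac34 \cdot \frac{31}{32}$. Call these pairs $(z,y)$
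\emph{selected}. There are at least $L N_k/2$ selected pairs.

Let $(z,y)$ be selected, and put $w = y^{-1}z \in \cK$. Since $z \in U_y$, we
have $\|m_y(z) - m_1(z)\| < 1/16$. Translating by $y^{-1}$ gives
\begin{equation} \label{atw}
m_1(w)(\cS(y^{-1},1)) \ge \tfrac34 \cdot \tfrac{31}{32} - \tfrac1{16}
> \tfrac58 ,
\end{equation}
along with $W^\mu(w) > \beta$ and $P^\mu_w(B(w,\epsilon_k/2)) \le 1/32$.

Choose $v \in J_k$ with $\|v - w\|_q < \eta\epsilon_k$. For large $k$, the
measure $P^\mu_v$ is defined and
\[
\|P^\mu_v - P^\mu_w\| \le \frac{2 \|\mu\| \eta \epsilon_k}{r\beta}
\le \frac1{32}.
\]
If $z' \notin B(w,\epsilon_k/2)$ then $z' \ne v$, and (\ref{stable}) gives
$\|m(w,z') - m(v,z')\| \le 8q\eta = 1/16$. In the integral defining $m_1(w)$,
first discard the ball $B(w,\epsilon_k/2)$, then replace $m(w,z')$ by
$m(v,z')$, and then replace $P^\mu_w$ by $P^\mu_v$. The total loss is at most
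$\frac1{32} + \frac1{16} + \frac1{32}$. So (\ref{atw}) gives
\begin{equation} \label{atv}
m_1(v)(\cS(y^{-1},1)) > \tfrac12 .
\end{equation}

\emph{Counting.} By Lemma \ref{branch}(2),
$\sum_{x \in \Gamma} m_1(v)(\cS(x,1)) \le C_1$. So for a given $v$, at most
$2C_1$ elements $y$ satisfy (\ref{atv}). The pair $(v,y)$ determines $z$,
because $z$ is within $\eta\epsilon_k$ of $yv$ and $I_k$ is
$\epsilon_k$-separated. Comparing the two counts of selected pairs,
\[
L N_k/2 \le 2 C_1 |J_k| \le 2 C_1 C_2 N_k .
\]
This contradicts the choice of $L$.
\end{proof}

\section{Proof of Theorem \ref{thm1}} \label{sect6}

By Lemma \ref{smooth}, we may assume that $f$ is $p$-regular. By Theorem
\ref{thm2}, $\cZ$ is countable. So the interval in Proposition \ref{prop1} is a
single point $\{t\}$. For $z \in \cZ$ and $\gamma \in \Gamma$, we have
$z(\gamma) = (\gamma^{-1}z)(1) = t$. By (\ref{ZK}), $\cK$ consists of the
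constant function $t$, and Proposition \ref{prop2} gives
$\varphi - t \in \ell^q(\Gamma)$. As $|df| \to 0$ at infinity and $X_0/\Gamma$
is compact, $f(x) \to t$ when $x$ goes to infinity within $X_0$.

Use polar coordinates at $o$, in which $d\vol = J(s,\xi) \, ds \, d\xi$. Since
the curvature is at most $-1$,
\begin{equation} \label{jac}
J(s+u,\xi) \ge e^{(n-1)u} J(s,\xi) \quad \text{for } u \ge 0.
\end{equation}
Put $f_\xi(s) = f(c_\xi(s))$. For almost all $\xi$, we have
$\int_0^\infty |f_\xi'|^p J \, ds < \infty$. Then (\ref{jac}) and H\"older's
inequality show that $f_\xi'$ is integrable on $[1,\infty)$, so $f_\xi$ has a
limit at infinity. For all but countably many $\xi$, the ray $c_\xi$ meets
$X_0$ at arbitrarily large times. Hence the limit is $t$ for almost all $\xi$,
and
\[
|f_\xi(s) - t| \le \int_0^\infty |f_\xi'(s+u)| \, du .
\]
Minkowski's inequality and (\ref{jac}) now give
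\[
\|f - t\|_{L^p(X)} \le \|df\|_{L^p(X)} \int_0^\infty e^{-(n-1)u/p} \, du
< \infty ,
\]
which is the assertion of Theorem \ref{thm1}. \qed

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $f$ be $p$-harmonic with $df \in L^p$. By Theorem \ref{thm1},
$f - t \in W^{1,p}(X)$ for some constant $t$. As $X$ is complete, $f - t$ is a
$W^{1,p}$-limit of compactly-supported functions. Using these as test functions
gives $\int_X |df|^p = 0$. A square-integrable harmonic $1$-form on $X$ is
closed and coclosed, so it is the differential of a harmonic function with
finite energy, and hence vanishes. The Hodge star operator gives the statement
in degree $n-1$.
\end{proof}

\section{Proof of Theorem \ref{thm3}} \label{sect7}

Now let $X$ be a Cayley graph of $\Gamma$, with $o$ the identity vertex and
with length as its volume measure. Give the edges a common length, small enough
that $\partial X$ has a metric $d_o$ comparable to $e^{-(\cdot|\cdot)_o}$
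\cite[Chapter III.H.3]{BH}. For each $\xi$, let $c_\xi$ be the
lexicographically first ray from $o$ to $\xi$. Let $f$ be a function on
$\Gamma$ with $\ell^p$ gradient, extended linearly over the edges. Then $f$ is
Lipschitz and $\rho_1 \in L^p$, which takes the place of $p$-regularity.

The inequalities (\ref{hyp})--(\ref{g3}), the monotonicity of
$(c_\xi(s)|y)_o$, and the bound on $d(c_{g\xi}(s), gc_\xi(s))$ hold up to fixed
constants. Balls grow at most exponentially, and there are no horoballs. The
proofs of Lemmas \ref{cantor} and \ref{inward}, and all of Sections \ref{sect4}
and \ref{sect5}, use only these facts and (\ref{mean}). They apply with
different constants.

In the proof of Proposition \ref{prop1}, the function
$\xi \mapsto f_i(c_\xi(R))$ is no longer continuous, and we replace it as
follows. Take $R$ to be a multiple of the edge length, and let
$V_R = \{ c_\xi(R) : \xi \in \partial X \}$. For $v \in V_R$, let $O_v$ be the
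open $e^{-R}$-neighborhood of $\{ \xi : c_\xi(R) = v \}$. Let $\{\chi_v\}$ be a
partition of unity subordinate to this cover of $\partial X$, and put
\[
u_i = \sum_{v \in V_R} f_i(v) \chi_v .
\]
If $O_v$ meets $O_{v'}$ then $d(v,v') \le C$. Let $\varrho_i(v)$ be the
oscillation of $f_i$ on the closed ball of radius $C$ around $v$. On $O_v$,
both $u_i(\xi)$ and $f_i(c_\xi(R))$ are within $\varrho_i(v)$ of $f_i(v)$. So
$u_I(O_v)$ lies in a box with sides $2\varrho_i(v)$, and for $|I| = n-1$,
\[
\vol_{n-1}(u_I(\partial X)) \le 2^{n-1} \sum_{v \in V_R} \sum_{i \in I}
\varrho_i(v)^{n-1}.
\]
As $\varrho_i \in \ell^p \subset \ell^{n-1}$, the right-hand side tends to zero
as $R \to \infty$. So does $\sup_\xi |u_i(\xi) - f_i(c_\xi(R))|$. We can
therefore choose $R_N$ so that (\ref{smallvol}) holds and the latter supremum
is at most $1/N$ for $i \le N$. The proof of Proposition \ref{prop1} then goes
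through, with an additional error $1/N$ in each use of Lemma \ref{inward}. When
one passes to the limit in (\ref{approx}), the rays converge only up to a
bounded distance. The resulting error tends to zero as $s \to \infty$, and is
absorbed into $\omega_{f_i}$.

As in Section \ref{sect6}, we conclude that $f$ tends to a constant $t$ at
infinity. The group $\Gamma$ is nonamenable, so $\|h\|_p \le C \|dh\|_p$ for
all finitely-supported functions $h$ on $\Gamma$. Apply this to
$h = \max\{ |f - t| - \epsilon, 0 \}$ and let $\epsilon \to 0$. It follows that
$f - t \in \ell^p(\Gamma)$. \qed

\medskip
\noindent
{\bf Remark :} We expect a rigidity statement at the critical exponent: if $M$
is compact and $H^1_{(p)}(X) \ne 0$ for every $p > n-1$, then $M$ should be
homotopy equivalent to a real hyperbolic manifold. We do not prove this here.

\begin{thebibliography}{99}

\bibitem{Adams} S. Adams, Trees and amenable equivalence relations,
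Ergodic Theory Dynam. Systems 10 (1990), 1--14.

\bibitem{Anderson} M. Anderson, $L^2$ harmonic forms and a conjecture of
Dodziuk--Singer, Bull. Amer. Math. Soc. 13 (1985), 163--165.

\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres and O. Schramm,
Group-invariant percolation on graphs, Geom. Funct. Anal. 9 (1999), 29--66.

\bibitem{Bourdon} M. Bourdon, Structure conforme au bord et flot
g\'eod\'esique d'un CAT$(-1)$-espace, Enseign. Math. 41 (1995), 63--102.

\bibitem{BK} M. Bourdon and B. Kleiner, Some applications of
$\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces,
Groups Geom. Dyn. 9 (2015), 435--478.

\bibitem{BP} M. Bourdon and H. Pajot, Cohomologie $\ell_p$ et espaces de
Besov, J. Reine Angew. Math. 558 (2003), 85--108.

\bibitem{BH} M. Bridson and A. Haefliger, Metric Spaces of Non-Positive
Curvature, Springer, Berlin, 1999.

\bibitem{DS} L. Di Cerbo and M. Stern, Price inequalities and Betti number
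growth on manifolds without conjugate points, arXiv:1704.06354.

\bibitem{Dodziuk} J. Dodziuk, $L^2$ harmonic forms on rotationally symmetric
Riemannian manifolds, Proc. Amer. Math. Soc. 77 (1979), 395--400.

\bibitem{DX} H. Donnelly and F. Xavier, On the differential form spectrum of
negatively curved Riemannian manifolds, Amer. J. Math. 106 (1984), 169--185.

\bibitem{Eberlein} P. Eberlein, Lattices in spaces of nonpositive curvature,
Ann. of Math. 111 (1980), 435--476.

\bibitem{GLP} D. Gaboriau, G. Levitt and F. Paulin, Pseudogroups of isometries
of $\R$ and Rips' theorem on free actions on $\R$-trees,
Israel J. Math. 87 (1994), 403--428.

\bibitem{Gromov} M. Gromov, Asymptotic invariants of infinite groups, in
Geometric Group Theory, Vol. 2, Cambridge Univ. Press, 1993.

\bibitem{HW} W. Hurewicz and H. Wallman, Dimension Theory,
Princeton Univ. Press, 1941.

\bibitem{Lott} J. Lott, On the spectrum of a finite-volume negatively-curved
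manifold, Amer. J. Math. 123 (2001), 185--205.

\bibitem{McMullen} C. McMullen, Winning sets, quasiconformal maps and
Diophantine approximation, Geom. Funct. Anal. 20 (2010), 726--740.

\bibitem{OA1} OpenAI, The Singer conjecture in dimension four, preprint,
github.com/openai/math, September 2026.

\bibitem{OA2} OpenAI, A modulus proof of Cannon's conjecture, preprint,
github.com/openai/math, September 2026.

\bibitem{Pansu1} P. Pansu, Cohomologie $L^p$ des vari\'et\'es \`a courbure
n\'egative, cas du degr\'e 1, Rend. Sem. Mat. Univ. Politec. Torino,
special issue (1989), 95--120.

\bibitem{Pansu2} P. Pansu, Cohomologie $L^p$ et pincement,
Comment. Math. Helv. 83 (2008), 327--357.

\bibitem{Wilder} R. Wilder, Topology of Manifolds,
Amer. Math. Soc. Colloq. Publ. 32, 1949.

\end{thebibliography}
\end{document}
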